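\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\cB{{\mathcal B}}
\def\cM{{\mathcal M}}
\def\cS{{\mathcal S}}
\def\cY{{\mathcal Y}}
\def\sA{{\mathscr A}}
\def\sB{{\mathscr B}}
\def\sE{{\mathscr E}}
\def\sF{{\mathscr F}}
\def\sL{{\mathscr L}}
\def\sN{{\mathscr N}}
\def\sO{{\mathscr O}}
\def\e{\varepsilon}
\def\val{\operatorname{val}}
\def\Pic{\operatorname{Pic}}
\def\PGL{\operatorname{PGL}}
\def\odd{{\mathrm{odd}}}
\def\ordi{{\mathrm{ord}}}
\def\exc{{\mathrm{exc}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{sit}[thm]{Situation}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
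\title{The Brill-Noether theorem in rank $2$ with general determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a general curve, every rank-$2$ Brill-Noether locus with general fixed determinant has the expected dimension. We also determine exactly which of these loci are nonempty. For $k,k'\geq 3$, there is a stable bundle with general determinant, Euler characteristic $k-k'$ and $k$ independent sections if and only if $kk'\leq 3g-3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The classical Brill-Noether theorem \cite{k-l,g-h} says that on a general curve, the locus of line bundles of given degree with a given number of sections has the expected dimension, and is nonempty exactly when that dimension is nonnegative. A central goal of higher-rank Brill-Noether theory is a statement of the same kind for stable bundles; see \cite{ne} for a survey. The direct analogue already fails in rank $2$. Bertram and Feinberg \cite{b-f} and Mukai \cite{mu} found excess dimension for canonical determinant, and Osserman \cite{os} found it for other special determinants. Osserman and Teixidor i Bigas \cite{o-t} then constructed large families of components of more than the expected dimension. In each of these examples the determinant is constrained, and one may ask whether anything else can go wrong.

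In the present paper we show that nothing else can. We work in characteristic $0$. Given a smooth projective curve $X$ of genus $g$ and a line bundle $\sL$ of degree $d$, let $B^k(X,\sL)$ be the space of stable bundles $\sE$ of rank $2$ and determinant $\sL$ with $h^0(\sE)\geq k$. Set
$$k'=k-d+2g-2,\qquad \rho_{\sL}=3g-3-kk'.$$
Our main theorem is the following.

\begin{thm}\label{thm:main}
Let $g\geq 2$ and $k,k'\geq 1$. Let $X$ be a general curve of genus $g$, and $\sL$ a general line bundle of degree $d$ on $X$.
\begin{enumerate}
\item[(i)] Every irreducible component of $B^k(X,\sL)$ has dimension $\rho_{\sL}$. In particular, $B^k(X,\sL)$ is empty if $\rho_{\sL}<0$.
\item[(ii)] If $k,k'\geq 3$ and $\rho_{\sL}\geq 0$, then $B^k(X,\sL)$ is nonempty.
\end{enumerate}
\end{thm}

The hypothesis $k,k'\geq 3$ is needed in (ii), and Remark \ref{rem:small} settles the remaining cases. Thus nonemptiness is determined for all $(g,d,k)$. Two consequences are immediate.

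\begin{cor}
Let $g+2\leq d\leq 2g-2$, and set $m=g-1-d/2$. On a general curve, the largest number of independent sections of a stable bundle of rank $2$ with general determinant of degree $d$ is
$$\left\lfloor \sqrt{3g-3+m^2}-m\right\rfloor.$$
\end{cor}

\begin{cor}
On a general curve, consider the space of all stable bundles of rank $2$ and degree $d$ with at least $k$ sections, where $k,k'\geq 1$. Every component which dominates $\Pic^d(X)$ has the expected dimension $4g-3-kk'$. If $k,k'\geq 3$, such a component exists if and only if $kk'\leq 3g-3$.
\end{cor}

For fixed determinant, existence in smaller ranges was proved by Teixidor i Bigas \cite{te3} and by Lange, Newstead and Strehl \cite{l-n-s}. Bundles with few sections have been studied in detail; see for instance \cite{g-n,f-o}. Much less is known about upper bounds which apply to every component and every $k$. Bakker and Farkas \cite{ba-f} proved Mercat's conjecture in rank $2$ for general curves. Their bound holds for all determinants, but in degree $2g-2$ it allows about $g/2$ sections, compared with $\sqrt{3g-3}$ above. The closest counterpart to Theorem \ref{thm:main}(i) is the Petri theorem of \cite{te2} for canonical determinant, which enters into recent work on the Kodaira dimension of the moduli space of curves \cite{fa}. Our arguments do not depend on it.

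Following Eisenbud and Harris \cite{e-h} and Teixidor i Bigas \cite{te1}, we degenerate by splitting off elliptic curves. The difficulty in rank $2$ lies in the gluing. At a node, many vanishing orders may each single out a line in the same $2$-dimensional fiber. An existence proof can be arranged so that only a few lines occur, but an upper bound has to control every configuration. We therefore include the lines in the induction, as a ``marking'' of the bundle. A marked bundle has a ``weight,'' which counts the Brill-Noether conditions it satisfies, and a ``pattern'' prescribes which of the lines coincide. These terms are defined in Section \ref{sec:prelim}. The statement which carries the induction is as follows.

\begin{thm}\label{thm:marked}
Let $\pi$ be a separated pattern with $|\pi|$ blocks, and let $(X,P,\sL)$ be a general pointed curve of genus $g\geq 0$ with a general line bundle. Consider the stack of semistable bundles of rank $2$ and determinant $\sL$, with a marking of pattern $\pi$ at $P$. For every $w$, the locus of weight at least $w$ has dimension at most $3g-3+|\pi|-w$.
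\end{thm}

There are two main steps. In Section \ref{sec:dim} we choose a limit bundle of minimal discriminant, by combining elementary modifications in the style of Langton \cite{la} with Bogomolov's inequality \cite{bo}. This limit is semistable on both the elliptic curve and the curve of genus $g-1$. The elliptic curve induces a marking on the curve of genus $g-1$, which is described in Section \ref{sec:cross} and is no longer given by a pattern. In Section \ref{sec:limits} we specialize the elliptic curve to a Tate curve, as in the tropical proof of the classical theorem \cite{cdpr}, and show that the induced markings degenerate to separated patterns again. Existence is proved in Section \ref{sec:exist} by reversing the simplest case of this process.

\section{Preliminaries}\label{sec:prelim}

All fields have characteristic $0$, and we pass freely to algebraic closures. Dimensions are dimensions of stacks, with $\dim\emptyset=-\infty$. A bundle of determinant $\sL$ comes with an isomorphism $\det\sE\cong\sL$. On a nodal curve of genus $g$, the rank-$2$ bundles of determinant $\sL$ then form a smooth stack of dimension $3g-3$.

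A pointed curve with a line bundle is \textbf{generic} over a field $F$ if it is pulled back from the generic point of its moduli over $F$. If $F$ is not named, it is $\mathbb Q$. Our statements are constructible, so it suffices to prove them for generic objects. Twisting by multiples of the marked points preserves genericity.

Fix a curve $X$ and a smooth point $P$. Given a rank-$2$ bundle $\sE$ and a line $\ell\subset\sE|_P$, let $\sE^{\ell}\subset\sE$ be the subsheaf of sections whose value at $P$ lies in $\ell$. For any bundle $\sF$, set $\nu(\sF)=\min(h^0(\sF),h^1(\sF))$.

\begin{defn}
Let $I\subset\ZZ$ be a finite interval. A \textbf{marking} of $\sE$ is a tuple $(\ell_a)_{a\in I}$ of lines in $\sE|_P$. We call the bundles $\sE(aP)$ the \textbf{plain terms}, and the bundles $\sE^{\ell_a}(aP)$ the \textbf{marked terms}. The \textbf{weight} is
$$\sum_{a\in\ZZ}\nu(\sE(aP))+\sum_{a\in I}\nu(\sE^{\ell_a}(aP)).$$
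\end{defn}

The weight is upper semicontinuous. If $X$ is smooth and $\sE$ is semistable, there is a bounded range of $a$, depending only on the genus and degree, outside of which $\nu$ vanishes for any choice of lines. We say $I$ is \textbf{large} if it contains this range. In that case, extend the marking arbitrarily to $\ZZ$. The terms form a chain $\cdots\subset\sE_n\subset\sE_{n+1}\subset\cdots$, which we index so that $\chi(\sE_n)=n$. The set
\begin{equation}\label{eq:partition}
\{(i,j): i,j\geq 1,\ h^0(\sE_{i-j})\geq i\}
\end{equation}
is the Young diagram of a partition, the \textbf{partition} of the marked bundle. It has $\nu(\sE_n)$ boxes with $i-j=n$, so its number of boxes is the weight.

\begin{defn}
A \textbf{pattern} $\pi$ is a division of $I$ into disjoint nonempty subsets, called \textbf{blocks}. Let $\Delta_{\pi}\subset(\PP^1)^I$ be the set of tuples which are constant on each block. A marking has pattern $\pi$ if it is constant on each block. We say $\pi$ is \textbf{separated} if, whenever $a$ and $a+1$ lie in different blocks, one of the two blocks is a singleton. The \textbf{size} of a point of $(\PP^1)^I$ is the least $|\pi|$ among separated $\pi$ for which $\Delta_\pi$ contains it.
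\end{defn}

To \textbf{isolate} an index is to make it a singleton block. We write $\tau_a$ for the separated pattern whose blocks are the nonempty sets among $\{b:b<a\}$, $\{a\}$ and $\{b:b>a\}$.

\begin{notn}
Let $X$ be smooth of genus $g$, fix $\sL$, and let $W\subset(\PP^1)^I$ be closed and $\PGL_2$-invariant. We write $\cM_W$ for the stack of semistable bundles of determinant $\sL$ with a marking which lies in $W$ under one, hence any, identification $\PP(\sE|_P)\cong\PP^1$. Let $\cM^w_W$ be the locus of weight at least $w$, and set
$$e(W)=\max_w\,(\dim\cM^w_W+w)-(3g-3).$$
\end{notn}

Theorem \ref{thm:marked} thus asserts that $e(\Delta_\pi)\leq|\pi|$. Equivalently, $e(W)\leq n$ whenever all points of $W$ have size at most $n$.

We will use two standard facts about the closure, in a model over a DVR, of an irreducible closed subset $Z$ of the generic fiber. Every component of its special fiber has dimension $\dim Z$. Also, every closed point of its special fiber is the reduction of a point, over a finite extension, of any given dense open subset of $Z$.

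\begin{lem}\label{lem:specialize}
Let $(X,P,\sL)$ be defined over $F$, let $W$ be defined over $F((t))$, and let $W_0$ be the special fiber of the closure of $W$. Then $e(W)\leq e(W_0)$.
\end{lem}

\begin{proof}
By Langton's theorem \cite{la}, a semistable bundle over $F((t))$ has a semistable reduction. After a finite extension we may rescale so that the isomorphism of determinants extends as well. Hence the closure of any component of $\cM^w_W$ has nonempty special fiber. This fiber has the same dimension as the component, and lies in $\cM^w_{W_0}$.
\end{proof}

\section{Markings on reducible curves}\label{sec:cross}

We next describe how a marking passes across one component. Let $D\cup Y$ be a nodal curve, where $Y$ is smooth and meets $D$ in a single point $Q$. A \textbf{twist} of a bundle is its tensor product with a line bundle which is $\sO(iQ)$ on one side of the node and $\sO(-iQ)$ on the other.

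\begin{lem}\label{lem:cross}
Let $\sF$ have rank $2$ on $D\cup Y$, with $\chi(\sF|_Y)\in\{0,1\}$. Define $\sF'$ and $\e$ as follows.
\begin{enumerate}
\item[(i)] If $\chi(\sF|_Y)=0$, set $\sF'=\sF|_D(-Q)$ and $\e=h^0(\sF|_Y)$.
\item[(ii)] If $\chi(\sF|_Y)=1$, choose a line $\ell'\subset\sF|_Q$ and set $\sF'=(\sF|_D)^{\ell'}$. Set $\e=h^0(\sF|_Y)-1$ if $\ell'$ is spanned by the value of a section of $\sF|_Y$, and $\e=h^0(\sF|_Y)$ otherwise.
\end{enumerate}
Then $\chi(\sF)=\chi(\sF')$ and $\nu(\sF)\leq\nu(\sF')+\e$. If $\e=0$, restriction identifies $H^0(\sF)$ with $H^0(\sF')$.
\end{lem}

\begin{proof}
The first claim follows from $\chi(\sF)=\chi(\sF|_D)+\chi(\sF|_Y)-2$. Let $U\subset H^0(\sF|_Y)$ be spanned by a section whose value spans $\ell'$, if we are in (ii) and there is one. Otherwise let $U=0$. The sections of $\sF$ restricting into $U$ form a subspace of codimension at most $\e$, which restriction to $D$ identifies with $H^0(\sF')$.
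\end{proof}

Now let $\sE$ be marked at a point $P\in Y$, and apply the lemma to a suitable twist of each term with index in $I$. If $\deg\sE|_Y$ is even, the marked terms fall under (ii). If it is odd, the plain terms do. In either case we obtain lines $(\ell'_a)_{a\in I}$ at $Q$, which we call the \textbf{induced marking}. Up to a shift of indices, which we suppress, the bundles $\sF'$ are distinct terms of $\sE|_D$ with this marking. The sum of the numbers $\e$ is the \textbf{loss}. In (ii) we choose $\ell'$ so that $\e=0$ whenever possible.

\begin{ex}\label{ex:rational}
Let $Y=\PP^1$. If $\sE|_Y\cong\sO(i)^{\oplus 2}$, then $\ell'_a=\ell_a$ under the natural identification of projectivized fibers, and there is no loss. If $\sE|_Y\cong\sO(i)\oplus\sO(i-1)$, call the fibers of $\sO(i)$ \textbf{positive}. Then every $\ell'_a$ is the positive line, and the loss is the number of $a$ for which $\ell_a$ is positive.
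\end{ex}

For elliptic curves we use Atiyah's classification \cite{at}. In odd degree there is a unique semistable rank-$2$ bundle with given determinant, and it is stable. In degree $0$, a semistable bundle is either a sum $\sA\oplus\sB$ of line bundles of degree $0$, or the nonsplit extension of such an $\sA$ by itself.

\begin{sit}\label{sit:elliptic}
The curve $Y$ has genus $1$, the bundle $\sE_Y=\sE|_Y$ is semistable with determinant $\sL_Y$, and $(Y,P,Q,\sL_Y)$ is generic. After twisting, $\deg\sE_Y$ is $-1$ or $0$. We identify $\Pic^1(Y)$ with $Y$, and set $\xi_a=\sO(aP-(a-1)Q)$. Let $x:Y\to\PP^1$ be the double cover given by $\sL_Y^{-1}(Q)$ in degree $-1$, and by $\sL_Y^{-1}(P+Q)$ in degree $0$. The points $x_a=x(\xi_a)$ are distinct by genericity. The marking at $P$ has a separated pattern $\pi$.
\end{sit}

\begin{lem}\label{lem:odd}
Let $\sF$ be stable of rank $2$ and degree $-1$ on $Y$, and let $R\in Y$. For $\xi\in\Pic^1(Y)$, the bundle $\sF\otimes\xi$ has a unique section up to scalars, and it vanishes nowhere. Taking its value at $R$ defines a map $Y\to\PP(\sF|_R)$, which is the double cover given by $(\det\sF)^{-1}(R)$.
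\end{lem}

\begin{proof}
The first claim follows from stability and Riemann-Roch. The value lies in $\ell$ exactly when $h^0(\sF^{\ell}\otimes\xi)\neq 0$, with the modification taken at $R$. Since $\sF^{\ell}$ is semistable of degree $-2$, this says that $\xi^{-1}$ is one of its two Jordan-H\"older factors. Their product is $(\det\sF)(-R)$.
\end{proof}

There are three cases to consider in Situation \ref{sit:elliptic}.

\subsection*{The odd case}
Suppose $\deg\sE_Y=-1$. The twisted terms on $Y$ are $\sE_Y\otimes\xi_a$ and $\sE_Y^{\ell_a}\otimes\xi_a$. By Lemma \ref{lem:odd}, the plain terms give no loss, and $(\ell'_a)$ is projectively equivalent to $(x_a)$. Let $\hat\ell_a$ be the line at $P$ spanned by the section of $\sE_Y\otimes\xi_a$. These lines are also distinct. The marked term of index $a$ gives loss $1$ if $\ell_a=\hat\ell_a$, and no loss otherwise. Hence each block contributes at most $1$, and when it does, its line is one of finitely many.

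\subsection*{The ordinary case}
Suppose $\deg\sE_Y=0$. The twisted terms are $\sE_Y(aP-aQ)$ and $\sE_Y^{\ell_a}\otimes\xi_a$. We call $\sE_Y$ \textbf{ordinary} if $h^0(\sE_Y(aP-aQ))=0$ whenever $a$ or $a+1$ is in $I$. Then $H^0(\sE_Y\otimes\xi_a)$ maps isomorphically to the fibers at both $P$ and $Q$. So there is no loss, and $\ell_a\mapsto\ell'_a$ is an isomorphism of projective lines.

Call a line \textbf{distinguished} if it is the fiber of a subbundle of degree $0$. If $\ell_a$ is distinguished, so is $\ell'_a$. If $\ell$ is not distinguished, then $\sE_Y^{\ell}$ is stable, and Lemma \ref{lem:odd} gives an isomorphism $\gamma_{\ell}:\PP^1\to\PP(\sE_Y|_Q)$ such that
\begin{equation}\label{eq:gamma}
\ell'_a=\gamma_{\ell}(x_a)\quad\text{whenever }\ell_a=\ell.
\end{equation}

Suppose $\sE_Y=\sA\oplus\sB$ with $\sA\not\cong\sB$. Choose coordinates on both projectivized fibers in which $\sB$ is $0$ and $\sA$ is $\infty$, and let $c_a$ be the coordinate of $\ell_a$. The section of $\sA\otimes\xi$ vanishes at the point $\sA+\xi$, and similarly for $\sB$. Comparing values at $P$ and $Q$ gives
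\begin{equation}\label{eq:phi}
\ell'_a=c_a\phi(\xi_a),\qquad
\operatorname{div}\phi=[Q-\sA]+[P-\sB]-[P-\sA]-[Q-\sB].
\end{equation}
Thus, up to a scalar, $\phi=(x-\alpha)/(x-\beta)$ with $\alpha=x(Q-\sA)$ and $\beta=x(P-\sA)$.

\subsection*{The exceptional case}
Suppose $\deg\sE_Y=0$ and $h^0(\sE_Y(aP-aQ))\neq 0$ for some $a$ with $a,a+1\in I$. Since $\sL_Y$ is generic, $a$ is unique and $\sE_Y$ splits. After twisting and reindexing we have $a=0$ and $\sE_Y=\sA\oplus\sB$, with $\sA=\sO$ and $\sB=\sL_Y$. The plain terms give a total loss of $1$. The indices other than $0$ and $1$ behave as in the ordinary case.

If $c_0\neq\infty$, the index $0$ gives no loss, and $\ell'_0=0$. If $c_0=\infty$, its term is $\sO(Q)\oplus\sL_Y(Q-P)$, which gives loss $1$ for any choice of $\ell'_0$. We then call the block of $0$ \textbf{frozen}. Similarly, if $c_1\neq 0$ there is no loss at the index $1$, and $\ell'_1=\infty$. If $c_1=0$, the term is $\sO\oplus\sL_Y(P)$, which gives loss $1$ for any $\ell'_1$, and we call the block of $1$ frozen. The total loss is therefore one more than the number of frozen blocks.

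We make the following choice. Since $\pi$ is separated, at most one frozen block contains an index other than $0$ and $1$. If there is such a block, we take both $\ell'_0$ and $\ell'_1$ equal to its coordinate $c\in\{0,\infty\}$. Otherwise we take $(\ell'_0,\ell'_1)=(0,\infty)$. Finally, a block is \textbf{active} if it is neither frozen nor contained in $\{0,1\}$.

\begin{notn}
We write $W_{\odd}$, $W_{\ordi}$ and $W_{\exc}$ for the closures in $(\PP^1)^I$ of the sets of induced markings in the three cases, taken over all identifications $\PP(\sE_Y|_Q)\cong\PP^1$. Here $\pi$ is fixed, and for $W_{\exc}$ we also fix which blocks are frozen, and at which values.
\end{notn}

\section{Limits of induced markings}\label{sec:limits}

We now bound $e(W)$ for these three families.

\begin{sit}\label{sit:limits}
The triple $(X',Q,\sL')$ is defined over an algebraically closed field $F$, and satisfies the conclusion of Theorem \ref{thm:marked} for all separated patterns. The function $e$ is computed on this triple. The data $(Y,P,Q,\sL_Y)$ is generic over $F$.
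\end{sit}

Each $e(W)$ takes its generic value on a dense open set of $(Y,P,Q,\sL_Y)$, so it is enough to bound it on a Zariski dense set. Let $K=F((t))$, with valuation $\val$, and choose $N$ with $I\subset[2-N,N-2]$. We take Tate curves \cite[Chapter V]{si}
$$Y=\bar K^*/p^{\ZZ},\qquad Q=1,\quad P=q,\qquad \val p=4N,\quad \val q=1,$$
with $p,q\in K$. Then $\xi_a=q^a$. The \textbf{limit} of a $\bar K$-point means its reduction.

In the odd and ordinary cases we choose $\sL_Y$ so that $x(z)=\mathsf X(mz)$, where $m\in K$, $\val m=N$, and $\mathsf X$ is Tate's $x$-coordinate. These choices are Zariski dense. Recall that $\mathsf X(z)=\mathsf X(1/z)$, and that $\val\mathsf X(z)=\val z$ for $0<\val z<2N$. Also $\val\mathsf X(z)\leq 0$ if $\val z=0$, and $\val\mathsf X(z)\geq 2N$ if $\val z=2N$. In particular,
$$\val x_a=N+a.$$

Composing with an element of $\PGL_2$ of the valuation ring does not change the size of a limit. Up to such a composition, every $\gamma\in\PGL_2(\bar K)$ has the form $\gamma(y)=(y-c)/u$, where either $c=0$ or $\val c<\val u$.

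\begin{prop}\label{prop:odd}
For the above Tate curves, the limit of $W_{\odd}$ is $\bigcup_{a\in I}\Delta_{\tau_a}$. Consequently, in Situation \ref{sit:limits} we have $e(W_{\odd})\leq 3$.
\end{prop}

\begin{proof}
Consider $(\gamma(x_a))_a$. If $c=0$, the limit is $\infty$ where $N+a<\val u$, and $0$ where $N+a>\val u$. If $\val c<\val u$, at most one coordinate has finite limit. In both cases the limit lies in some $\Delta_{\tau_a}$. Conversely, for $\gamma(y)=y/x_a$ the orbit of the limit is dense in $\Delta_{\tau_a}$. The bound follows from Lemma \ref{lem:specialize}.
\end{proof}

In the two even cases we consider points $y_a=\gamma(c_a\phi_a)$, where $\phi_a=\phi(\xi_a)$ and $c_a\in\bar K^*$ is constant on blocks. After multiplying all $c_a$ by a common scalar, we may assume that
\begin{equation}\label{eq:normal}
y_a=c_a\phi_a,\qquad\text{or}\qquad y_a=(c_a\phi_a-1)/u\ \text{ with }\val u>0.
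\end{equation}
Set $\delta=0$ in the first case and $\delta=\val u$ in the second. When $\delta>0$, call an index \textbf{visible} if its coordinate has finite limit, and call a block \textbf{rich} if it has at least two visible indices. If $b$ is visible, then $c_b\phi_b$ is a unit, so for $a$ in the same block we have
\begin{equation}\label{eq:visible}
\val(y_a-y_b)=\val(\phi_a/\phi_b-1)-\delta.
\end{equation}

\begin{prop}\label{prop:ord}
In Situation \ref{sit:limits}, we have $e(W_{\ordi})\leq|\pi|+3$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:specialize}, it suffices to show that every limit has size at most $|\pi|+3$. The stack of ordinary bundles is irreducible. We may therefore restrict to the points \eqref{eq:normal}, with $\alpha,\beta\in\bar K^*$ different from each other and from the $x_a$. Inverting $\phi$ beforehand if necessary, assume $\val\beta\leq\val\alpha$.

Call $a$ \textbf{low} if $\val x_a<\val\beta$, \textbf{high} if $\val x_a>\val\alpha$, and \textbf{middle} otherwise. We have $\{\alpha,\beta\}=\{x(z),x(qz)\}$ for some $z$. So either $\val\alpha=\val\beta+1$, or both valuations are at most $1$, or both are at least $2N-1$. In the last two cases all indices are high, or all are low.

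Define the \textbf{depth} of a low or high index to be the positive number
$$d_a=\begin{cases}\val(\alpha-\beta)-\val x_a:& a\text{ low},\\
\val(\alpha-\beta)+\val x_a-\val(\alpha\beta):& a\text{ high}.\end{cases}$$
The identity
$$\frac{\phi_a}{\phi_b}-1=\frac{(x_a-x_b)(\alpha-\beta)}{(x_a-\beta)(x_b-\alpha)}$$
shows that $\val(\phi_a/\phi_b-1)=\min(d_a,d_b)$ if $a\neq b$ are both low or both high. For any other pair $a<b$, this valuation is at most
$$\max(\val x_a,\val\beta)-\min(\val x_b,\val\alpha)\leq 0.$$

Suppose first that $\delta>0$. By \eqref{eq:visible}, the visible indices of a rich block are either exactly its low indices of depth at least $\delta$, or exactly its high indices of depth at least $\delta$. Those of depth greater than $\delta$ have a common limit. Let $r_-$ be the largest low index of depth at least $\delta$, and $r_+$ the smallest such high index, when they exist. Form a new pattern with the following blocks:
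\begin{itemize}
\item the singletons of $\pi$, together with $\{r_-\}$ and $\{r_+\}$;
\item for each other block of $\pi$, its remaining visible indices;
\item all remaining indices, which have limit $\infty$.
\end{itemize}
There are at most $|\pi|+3$ blocks, and the limit is constant on each. If $a\neq r_{\pm}$ is visible in a rich block, then its neighbors are on the same side and have depth at least $\delta$. Since $\pi$ is separated, each neighbor is a singleton or lies in the new block of $a$. Thus the new pattern is separated.

Now suppose $\delta=0$. Within a block, the low indices have a common limit, and so do the high ones. If all indices are low or all are high, the size is at most $|\pi|$. Otherwise $\val\phi_a$ is $0$ for low $a$ and $1$ for high $a$. So in each block, at most one of these two limits differs from $0$ and $\infty$. There are at most two middle indices, and no low index is adjacent to a high one.

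If exactly one middle index is not a singleton, we isolate it. If two are not, they are consecutive indices $a,a+1$ in the same block, with $\val\phi_a\leq 0$ and $\val\phi_{a+1}\geq 1$. When $\val c_a\geq 0$, the index $a+1$ and the high indices of this block have limit $0$, and we isolate $a$. When $\val c_a<0$, the index $a$ and the low indices of this block have limit $\infty$, and we isolate $a+1$.

Keep all the singletons. Group the other indices into those with limit $0$, those with limit $\infty$, and what remains of each block of $\pi$. This gives at most $|\pi|+3$ blocks. Adjacent indices which are not singletons lie in the same block of $\pi$ and have the same limit, so the new pattern is separated.
\end{proof}

The exceptional case has a loss of at least $1$, so we need a better bound. Limits of individual markings do not provide it. We recover the missing dimension by letting the determinant move.

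\begin{prop}\label{prop:exc}
In Situation \ref{sit:limits}, we have $e(W_{\exc})\leq h+2$, where $h$ is the number of active blocks.
\end{prop}

\begin{proof}
Choose $p$ and $q$ so that all but finitely many $\sL_Y$ give the generic value of $e$. Let $\sL_Y$ correspond to $v\in\bar K^*$. We consider those $v$ for which
\begin{equation}\label{eq:v}
s:=-\val v\in[0,1],\qquad \val(1-v)=-s,\qquad \val(1-qv)=0.
\end{equation}
We claim the following.
\begin{enumerate}
\item[(A)] For every such $v$, every limit of $W_{\exc}$ has size at most $h+3$.
\item[(B)] A point which is a limit for some $v$ with $s=0$, and also for some $v$ with $s=1$, has size at most $h+2$.
\end{enumerate}

Let $\theta(z)=(1-z)\prod_{n\geq 1}(1-p^nz)(1-p^n/z)$. By \eqref{eq:phi} we may take
$$\phi(z)=\frac{\theta(z)\,\theta(vz/q)}{\theta(z/q)\,\theta(vz)}.$$
For $z=q^a$ with $a\in I\smallsetminus\{0,1\}$, this agrees up to a factor $1+O(t^{2N})$ with
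$$\frac{(1-z)(q-vz)}{(q-z)(1-vz)}=1+\frac{z(1-q)(1-v)}{(q-z)(1-vz)}.$$
Hence $\phi_a$ is a unit, and $\val(\phi_a-1)$ equals the depth
$$d_a:=\begin{cases}-a:& a\leq -1,\\ a-1-s:& a\geq 2.\end{cases}$$
If $d_a=d_b$ with $b\leq -1$ and $a\geq 2$, then $s\in\{0,1\}$. In this case $(\phi_a-1)/(\phi_b-1)$ has the same reduction as $q^sv$, which is not $1$ by \eqref{eq:v}. Therefore
\begin{equation}\label{eq:depth}
\val(\phi_a/\phi_b-1)=\min(d_a,d_b)\quad\text{for all distinct }a,b\notin\{0,1\}.
\end{equation}

Suppose $\delta=0$. By \eqref{eq:depth}, the indices of an active block other than $0$ and $1$ have a common limit, except possibly the index $2$ when $s=1$. We remove $0$ and $1$ from the active blocks, and treat them as follows.
\begin{itemize}
\item Suppose no frozen block has an index outside $\{0,1\}$. We isolate $0$ and $1$, and also $2$ if $s=1$. Here $0$ and $1$ have different limits.
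\item Suppose the block of $0$ is frozen at $\infty$ and has such an index. We adjoin $1$ to it and isolate $2$. The index $-1$ is already in this block or a singleton.
\item Suppose the block of $1$ is frozen at $0$ and has such an index. We adjoin $0$ to it and isolate $-1$. The index $2$ is already in this block or a singleton.
\end{itemize}
Each resulting pattern is separated. So the size is at most $h+3$. It is at most $h+2$ if $s=0$, or if $0$ and $1$ have the same limit.

Suppose $\delta>0$. The indices $0$ and $1$ and all frozen indices have limit $\infty$. So an index is visible exactly when its limit differs from that of $0$, a condition which does not depend on coordinates. By \eqref{eq:visible} and \eqref{eq:depth}, the visible indices of a rich block are exactly its indices outside $\{0,1\}$ of depth at least $\delta$. Those of depth greater than $\delta$ have a common limit. Let $r_-\leq -1$ and $r_+\geq 2$ be the integers of depth at least $\delta$ nearest to $\{0,1\}$. Form the new pattern as in the case $\delta>0$ of Proposition \ref{prop:ord}, but place $0$ and $1$ in the last block. It is separated for the same reason, and has at most $h+3$ blocks. This proves (A). Note that $r_{\pm}$ needs to be isolated only if it is visible in a rich block.

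For (B), let $\delta$ and $\delta'$ belong to the descriptions with $s=0$ and $s=1$ respectively. We may assume $\delta>0$. Then $0$ and $1$ have the same limit, so we may also assume $\delta'>0$. We use the pattern of the first description, in which $r_-=-n$ and $r_+=n+1$ with $n=\lceil\delta\rceil$. We may assume that both are visible in rich blocks.

In the second description $r_+$ has depth $n-1$, so $0<\delta'\leq n-1$. In that description, all visible indices other than $r_+$ in the block of $r_-$ have depth at least $n>\delta'$, so they have a common limit. Moreover, the index $r_-+1\leq -1$ has depth $n-1$ in both descriptions, and $\delta'\leq n-1<\delta$. If it lay in the block of $r_-$, it would be both visible and invisible. Hence it is a singleton of $\pi$. So $r_-$ need not be isolated, and (B) follows.

We now let $v$ vary. Fix $w$, and suppose that $\cM^w_{W_{\exc}}$ is nonempty of dimension $n_0$ for general $v$. Let $g'$ be the genus of $X'$. We must show that
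\begin{equation}\label{eq:goal}
n_0+w\leq 3g'-3+h+2.
\end{equation}
Write $\cM=\cM_{(\PP^1)^I}$. The loci $\cM^w_{W_{\exc}}$, for $v$ in a dense open subset of $Y$, form a family in $\cM\times Y$. Choose a component $\cS$ of this family which dominates $Y$ and has dimension $n_0+1$.

The special fiber of the minimal regular model of $Y$ is a cycle of rational curves, indexed by $\val v$ modulo $4N$. Remove all its components except those with $s=0$ and $s=1$, and remove the reductions of $1$ and $q^{-1}$. This leaves a regular model $\cB$ whose special fiber consists of two curves $B_0$ and $B_1$ meeting at a point $o$. The points of $Y$ which reduce into $\cB$ are those satisfying \eqref{eq:v}.

Let $\cS_0$ be the special fiber of the closure $\bar\cS$ of $\cS$ in $\cM\times\cB$. It is nonempty by Langton's theorem, and has pure dimension $n_0+1$. All its points have weight at least $w$. By (A), their markings have size at most $h+3$. If some component has image of dimension $n_0+1$ in $\cM$, then the hypothesis on $X'$ gives $n_0+1+w\leq 3g'-3+h+3$, which is \eqref{eq:goal}.

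Otherwise every component has the form $Z\times B_i$ with $\dim Z=n_0$. Fix one of them. The preimage in $\bar\cS$ of the Cartier divisor $B_{1-i}$ has pure codimension $1$ and contains $Z\times\{o\}$. So $Z\times\{o\}$ lies in a component of the form $Z'\times B_{1-i}$, and necessarily $Z'=Z$. Thus $\cS_0$ contains both $Z\times B_0$ and $Z\times B_1$. By (B), the markings on $Z$ have size at most $h+2$, and \eqref{eq:goal} follows again.
\end{proof}

\section{The dimension theorem}\label{sec:dim}

We work with the following degeneration in this section and the next.

\begin{sit}\label{sit:smoothing}
Let $(X',Q,\sL')$ be generic of genus $g-1\geq 0$, and let $(Y,P,Q,\sL_Y)$ be generic of genus $1$ over its field of definition. Glue $X'$ to $Y$ at $Q$. Choose a smooth projective surface fibered over a curve, having $X'\cup Y$ as a fiber, such that $P$ and the line bundle extend. Let $(X,P,\sL)$ be the geometric generic fiber.
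\end{sit}

The triple $(X,P,\sL)$ is generic. For $g\geq 2$ it is smooth and specializes to the generic point of a boundary divisor. For $g=1$ it specializes to a generic triple after $X'$ is contracted.

After a finite base change and minimal resolution, the special fiber becomes a chain $X'\cup R_1\cup\dots\cup R_m\cup Y$, where the $R_i$ are rational and $m\geq 0$.

\begin{lem}\label{lem:model}
A semistable rank-$2$ bundle on the generic fiber of this surface has a locally free extension $\sE$ with the following properties.
\begin{enumerate}
\item[(a)] The bundles $\sE|_{X'}$ and $\sE|_Y$ are semistable.
\item[(b)] Each $\sE|_{R_i}$ has one of the two forms in Example \ref{ex:rational}. We call $R_i$ even or odd accordingly.
\item[(c)] If two odd $R_i$ have only even ones between them, their positive lines do not correspond.
\item[(d)] If $\deg\sE|_Y$ is even, the positive line of the odd $R_i$ nearest to $Y$ does not correspond to a distinguished line of $\sE|_Y$.
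\end{enumerate}
\end{lem}

\begin{proof}
Set $\Delta(\sE)=4c_2(\sE)-c_1(\sE)^2$. Bogomolov's theorem \cite{bo} says that if $\Delta(\sE)<0$, there is a line subsheaf $\sN$ such that $2c_1(\sN)-c_1(\sE)$ has positive square and positive degree on ample classes. By the Hodge index theorem it then has positive degree on the fibers, contradicting semistability. So $\Delta\geq 0$ for all extensions, and we choose one with $\Delta$ minimal.

Let $D$ be a connected subchain of the special fiber. Let $\sN\subset\sE|_D$ be a line subbundle with quotient $\sN'$. The kernel of $\sE\to\sN'$ is another locally free extension, with Chern classes $c_1-D$ and $c_2-c_1\cdot D+\deg\sN'$. Its discriminant is $\Delta(\sE)-2(\deg\sN-\deg\sN')-D^2$. By minimality,
$$\deg\sN-\deg\sN'\leq -D^2/2.$$
If $D$ contains exactly one end of the chain, then $D^2=-1$, which gives (a) and (d). If it contains neither, then $D^2=-2$, which gives (b) and (c).
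\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:marked}]
We use induction on $g$, for all degrees and patterns at once. For $g=0$ a semistable bundle is $\sO(i)^{\oplus 2}$ and has weight $0$, so the statement holds.

For $g\geq 1$ we use Situation \ref{sit:smoothing}. Let $Z$ be a component of $\cM^w_{\Delta_\pi}$ on $X$. Adding a new block to $\pi$ replaces $Z$ by a $\PP^1$-bundle over it and does not lower the weight. So we may enlarge $I$ and $\pi$ whenever convenient, as long as $\pi$ stays separated. In particular, assume $I$ is large.

After a base change, $Z$ has a point over the function field of the base. Extend its bundle by Lemma \ref{lem:model}. The determinant of the extension differs from $\sL$ by a vertical divisor, so its restrictions to $X'$ and $Y$ are still generic. Take the closure of $Z$ in the stack of marked bundles with this determinant. Let $Z_0$ be a component of its special fiber through the chosen extension. Then $\dim Z_0=\dim Z$. Conditions (a)--(d) are open, so we may shrink $Z_0$ until they hold throughout.

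If $\sE_Y$, twisted to degree $0$, has $h^0(\sE_Y(aP-aQ))\neq 0$ at the generic point of $Z_0$ for some $a$, we enlarge $I$ to contain $a$ and $a+1$. We then add two \textbf{auxiliary} blocks of three indices each, bordered by singletons. After shrinking $Z_0$ again, exactly one of the three cases of Section \ref{sec:cross} applies, and the loss of each term is constant.

Apply Lemma \ref{lem:cross} successively to $Y,R_m,\dots,R_1$, starting with the terms indexed by $I$. This gives a marking on $X'$ and a total loss $\e$. All twists at the nodes come from vertical divisors, so by semicontinuity the marked bundle on $X'$ has weight at least $w-\e$.

Let $\cY$ be the stack of marked bundles with our fixed determinant on $R_1\cup\dots\cup R_m\cup Y$, together with a frame of determinant $1$ at the point where this curve meets $X'$. It has dimension $|\pi|+3$. Suppose that on the relevant stratum of $\cY$, the induced marking defines a map to some $W$ with fibers of dimension at most $f$. Then $Z_0$ maps to the stack $\cM_W^{w-\e}$ on $X'$ with fibers of dimension at most $f$. Hence
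$$\dim Z+w\leq 3g-6+e(W)+f+\e,$$
and it suffices to show that
\begin{equation}\label{eq:budget}
e(W)+f+\e\leq|\pi|+3.
\end{equation}

Suppose first that all $R_i$ are even. They then have no effect, and we may regard the frame as a frame of $\sE_Y|_Q$. There are four cases.

\emph{The odd case.} The bundle $\sE_Y$ is unique, and the induced marking determines the frame up to sign. The lines of $\e$ blocks have finitely many possibilities, so $f=|\pi|-\e$. Now \eqref{eq:budget} follows from Proposition \ref{prop:odd}.

\emph{The case $\sE_Y=\sA^{\oplus 2}$.} There are finitely many such bundles, and they are ordinary. We have $\ell'_a=\ell_a$, so we may take $W=\Delta_\pi$, $f=3$ and $\e=0$. Now \eqref{eq:budget} is the induction hypothesis.

\emph{The remaining ordinary case.} We claim $f=0$. We may assume that the auxiliary lines $\ell,\tilde\ell$ are distinct and not distinguished. By \eqref{eq:gamma}, the induced marking determines $\gamma_{\ell}$ and $\gamma_{\tilde\ell}$ in the coordinates of the frame. If $\sE_Y$ splits, then by \eqref{eq:phi} these maps agree exactly at $\alpha$ and $\beta$, which leaves finitely many choices for $\sE_Y$. There are also only finitely many nonsplit bundles. Given $\sE_Y$, its automorphisms act transitively on the lines which are not distinguished, so we may fix $\ell$. Then $\gamma_\ell$ determines the frame up to sign, and each $\ell'_a$ determines $\ell_a$. This proves the claim. Since $\e=0$, Proposition \ref{prop:ord} gives \eqref{eq:budget}.

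\emph{The exceptional case.} Suppose there are $h$ active blocks and $n$ frozen ones, so that $\e=n+1$. The bundle $\sE_Y$ is fixed. As in the previous case, the induced marking determines the frame and the lines of the active blocks, up to automorphisms and finitely many choices. The frozen lines are fixed, so $f=|\pi|-h-n$. Proposition \ref{prop:exc} gives \eqref{eq:budget}.

Finally, suppose some $R_i$ is odd. Let $\ell^*\subset\sE_Y|_Q$ correspond to the positive line of the odd component nearest to $Y$. By Example \ref{ex:rational} and (c), the marking induced on $X'$ is constant, and $\e=\e_Y+n^*$. Here $\e_Y$ is the loss on $Y$, and $n^*$ is the number of $a$ with $\ell'_a=\ell^*$.

In each of the three cases, loss $\e_Y$ occurs in codimension at least $\e_Y$ in the stack of marked bundles on $Y$. In the exceptional case, this is one condition on the bundle and one for each frozen block. The $n^*$ coincidences impose $n^*$ further conditions. Indeed, in the odd case $n^*\leq 1$, and a coincidence determines $\ell^*$. In the even cases $\ell^*$ is not distinguished, by (d). So by \eqref{eq:gamma} each block has at most one coincidence, which determines its line, and a frozen block has none.

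Thus our stratum of $\cY$ has dimension at most $|\pi|+3-\e$. It maps equivariantly onto the small diagonal $W\cong\PP^1$, so $f\leq|\pi|+2-\e$. By induction $e(W)\leq 1$, and \eqref{eq:budget} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
The locus $B^k(X,\sL)$ is determinantal, so its components have dimension at least $\rho_{\sL}$. Take $I$ large, and let $\pi$ consist of singletons. If $h^0(\sE)\geq k$, then for every marking the partition \eqref{eq:partition} contains the box $(k,k')$, so the weight is at least $kk'$. Theorem \ref{thm:marked} gives $\dim B^k(X,\sL)+|I|\leq 3g-3+|I|-kk'$.
\end{proof}

\section{Existence results}\label{sec:exist}

We now build the $k\times k'$ rectangle, adding about three boxes for each unit of genus. All intervals $I$ in this section are large. The \textbf{parity} of a box $(i,j)$ is that of $i-j$, and a \textbf{corner} of a partition is a removable box.

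We use the standard bound for degeneracy loci of flags \cite{ke-l}. Suppose $V_n$ are nested subbundles of rank $r+n$, mapping to a bundle of rank $r$. Consider the locus where the kernel on $V_{i-j}$ has dimension at least $i$ for every corner $(i,j)$ of $\lambda$. Its components have codimension at most $|\lambda|$. This applies to the locus of marked bundles whose partition contains $\lambda$, by taking $V_n=H^0(\sE_n(D))$ for a sufficiently ample divisor $D$ away from $P$, and restricting sections to $D$.

\begin{defn}
A partition $\lambda$ is \textbf{realizable} in genus $g$ and degree $d$ if, on a generic $(X,P,\sL)$ of this genus and degree, there is a semistable bundle with a marking of some pattern $\tau_a$ whose partition contains $\lambda$. This depends only on the parity of $d$.
\end{defn}

\begin{prop}\label{prop:step}
Suppose $\lambda$ is realizable in genus $g-1$ and degree $d-1$. Let $\mu$ be a partition obtained from $\lambda$ by adding boxes with the parity of $d-1$. In genus $g$ and degree $d$, these boxes correspond to marked terms. Let $\pi$ be a pattern in which the indices of these terms lie in distinct blocks.

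Then a generic $(X,P,\sL)$ of genus $g$ and degree $d$ carries a stable bundle with a marking of pattern $\pi$ whose partition contains $\mu$. If $\lambda$ is realized by a stable bundle, we may take all the terms to be stable.
\end{prop}

\begin{proof}
We use Situation \ref{sit:smoothing}, with $\sE_Y$ stable of degree $1$. We first find a suitable bundle on $X'$.

Let $W$ be the closure of $W_{\odd}$ over $F[[t]]$, for one of the Tate curves of Section \ref{sec:limits}. In $\cM_W$, consider the locus where the partition contains $\lambda$. Its components have dimension at least $3g-3-|\lambda|+1$. By Proposition \ref{prop:odd} and Theorem \ref{thm:marked}, its special fiber contains the given marked bundle and has dimension at most $3g-3-|\lambda|$. So a component through that point has nonempty generic fiber, of dimension at least $3g-3-|\lambda|$.

Within this generic fiber, the points whose partition is larger than $\lambda$ form a locus of smaller dimension, because $e(W_{\odd})\leq 3$. So do the points whose marking is outside the orbit of $(x_a)$: all but one of their lines coincide, so they have size at most $2$. The Tate curves are Zariski dense. Hence for generic $Y$ there is a semistable $\sE'$ on $X'$, with a marking projectively equivalent to $(x_a)$, whose partition is exactly $\lambda$. If the given bundle was stable, we may take $\sE'$ stable.

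Glue $\sE'$ to $\sE_Y$ so that this marking is the induced one. At $P$, give the line $\hat\ell_a$ to each block containing the index $a$ of a new box, and give general lines to the other blocks. Consider the stack of marked bundles of pattern $\pi$ on the smoothing, over the local ring of the base. It is smooth of relative dimension $3g-3+|\pi|$, and we work near the point just constructed. The twisted terms
$$\cdots\subset\sE^{\ell_a}(aP+aY)\subset\sE(aP+aY)\subset\sE^{\ell_{a+1}}((a+1)P+(a+1)Y)\subset\cdots$$
form a chain, which we index as $\sE_n$ with $\chi(\sE_n)=n$. Call $n$ \textbf{new} if $n=i-j$ for a box $(i,j)$ of $\mu\smallsetminus\lambda$.

If $n$ is not new, then $\sE_n$ has no loss. Let $D$ be a sum of sufficiently many sections meeting the special fiber in $X'\smallsetminus\{Q\}$. On the special fiber, Lemma \ref{lem:cross} identifies $H^0(\sE_n(D))$ with $H^0(X',\sE'_n(D))$ and shows that $H^1$ vanishes. So for $n$ not new, in the relevant range, the direct images of the $\sE_n(D)$ are nested subbundles. No corner of $\lambda$ has $i-j$ new. Hence the reduced locus $\Omega$ where $h^0(\sE_{i-j})\geq i$ for all corners of $\lambda$ has codimension at most $|\lambda|$.

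Let $(i,j)$ be a new box, and $n=i-j$. Since the partition of $\sE'$ is exactly $\lambda$, near our point of $\Omega$ we have
$$h^0(\sE_{n-1})=i-1,\qquad h^0(\sE_{n+1})=i.$$
The map of line bundles $H^0(\sE_{n+1})/H^0(\sE_{n-1})\to(\sE_{n+1}/\sE_n)|_P$ therefore gives one equation on $\Omega$. Where it vanishes, $h^0(\sE_n)\geq i$. On the special fiber we also have $h^0(\sE'_n)=i-1$. So a section of $\sE_{n+1}$ which does not come from $\sE_{n-1}$ is nonzero at the node, and hence nonzero on $Y$. Thus on the special fiber the equation says exactly that $\ell_a=\hat\ell_a$.

Imposing these equations for all new boxes gives a locus through our point of dimension at least $3g-3+|\pi|-|\mu|+1$. By Proposition \ref{prop:odd}, its special fiber has dimension at most
$$(3g-3-|\lambda|)+(|\pi|-|\mu\smallsetminus\lambda|).$$
It therefore meets the generic fiber, in marked bundles whose partition contains $\mu$.

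For stability, suppose a bundle on the smoothing is semistable on both components and stable on one. After base change and resolution, a line subbundle on the generic fiber extends to an invertible subsheaf which restricts injectively to each component. Adding degrees shows that it has less than half the total degree. This applies to $\sE$, since $\sE_Y$ is stable. Every term is semistable on $Y$, so it applies to every term if $\sE'$ is stable.
\end{proof}

\begin{cor}\label{cor:moves}
Each of the following moves takes a realizable partition to a partition realizable in genus one higher.
\begin{enumerate}
\item[(S)] Add at most three boxes with the parity of the degree. The parity of the degree changes.
\item[(D)] In even degree, add at most one even box. Then add either one odd box, or two odd boxes at which $i-j$ is smaller than at every other odd corner of the result. The degree remains even.
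\end{enumerate}
\end{cor}

\begin{proof}
For (S), apply Proposition \ref{prop:step} with a pattern $\tau_a$ which separates the new boxes.

For (D), apply it to the even box, using the pattern with one block. We obtain a stable $\sE$ with a constant marking $\ell$. The bundle $\sE^{\ell}$ is semistable of even degree, and has a constant marking giving the same chain $(\sE_n)$. The terms with $n$ odd are now the marked ones.

If $(i,j)$ is an odd box to be added and $n=i-j$, then $h^0(\sE_{n-1})\geq i-1$ and $h^0(\sE_{n+1})\geq i$. So some choice of line at the corresponding index gives $h^0(\sE_n)\geq i$. For one box, change only this line. For two boxes with indices $a<b$, use the line for $b$ at $b$, and the line for $a$ at all indices less than $b$. The result has pattern $\tau_a$ or $\tau_b$ respectively, and the terms at all other corners are unchanged.
\end{proof}

\begin{lem}\label{lem:fill}
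Let $3\leq k\leq k'$. Starting from the empty partition in even degree, the rectangle with $k$ rows and $k'$ columns can be reached in $\lceil kk'/3\rceil+1$ moves, of which the last two have type \textup{(S)}.
\end{lem}

\begin{proof}
Let $A_n$ be the set of boxes of the rectangle with $i+j=n+1$. The first move has type (D) and adds $A_1$ and $A_2$. If $k=3$, we add each remaining $A_n$ by a move (S). So assume $k\geq 4$. See Appendix \ref{app} for examples.

Number the even boxes $1,2,\dots$, in order of $n$ and then of $i$, and number the odd boxes in the same way. Let $\lambda(r,s)$ consist of the first $r$ even boxes and the first $s$ odd ones. The first three moves give $\lambda(1,2)$, $\lambda(4,2)$ and $\lambda(4,5)$. The last three moves will add the last three $A_n$, which have $3$, $2$ and $1$ boxes.

Before these last three moves, the partition is $\lambda(r,s)$ with $r-s$ equal to $-1$, $2$ or $-2$, according as none, one or both of $k,k'$ are even. Work backwards from it, removing three odd boxes if $r<s$ and three even boxes if $r>s$. The difference $r-s$ alternates between $-2$ and $1$ if $k$ and $k'$ are both even, and between $-1$ and $2$ otherwise. We stop at $\lambda(4+b,5+c)$ with $b\in\{0,1,2\}$, where $c=b+1$ if $k$ and $k'$ are both even, and $c=b$ otherwise.

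We check that these sets are partitions. This is clear if $k'=4$, so let $k'\geq 5$. For $(i,j)\in A_n$, the number of $(i,j+1)$ exceeds that of $(i,j)$ by an amount $G_n$ depending only on $n$. The number of $(i+1,j)$ exceeds it by $G_n+1$. Our sets contain the first three $A_n$ and miss the last three. So it suffices to have, for $4\leq n\leq k+k'-5$,
\begin{equation}\label{eq:gaps}
G_n\geq s-r\ \text{ for $n$ odd},\qquad G_n\geq r-s\ \text{ for $n$ even}.
\end{equation}
Counting boxes gives
$$G_n+G_{n+1}=\min(n,\ k,\ k'-2,\ k+k'-2-n).$$
The right side is concave in $n$. Hence $G_{n+2}-G_n$ is nonincreasing, and $G_n$ is concave on each parity class. From $G_1=0$ we get $G_3=1$ and $G_4=2$, and also $G_5=2$ if $k'\geq 6$. Let $\kappa$ be $1$ if $kk'$ is odd and $0$ otherwise. From $G_{k+k'-2}=\kappa$ we get $G_{k+k'-4}=1+\kappa$ and $G_{k+k'-5}=2-\kappa$. Concavity now gives the following bounds in our range. If $k$ and $k'$ are both even, then $G_n\geq 2$ for odd $n$ and $G_n\geq 1$ for even $n$. Otherwise $G_n\geq 1$ for odd $n$ and $G_n\geq 2$ for even $n$. This proves \eqref{eq:gaps}.

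It remains to reach $\lambda(4+b,5+c)$. If $(b,c)=(0,0)$ there is nothing to do. For $(0,1)$ and $(1,1)$ we use one move (D), and for $(2,2)$ and $(2,3)$ two moves (S). For $(1,2)$ we have $k'\geq 6$, and we change the third move so that it gives the partition with rows $4,2,2,1$. A move (D) then adds the box $(1,5)$, followed by $(1,6)$ and $(2,3)$, and gives $\lambda(5,7)$.

The moves in the preceding paragraph fall short of three boxes each by at most two boxes in total. Every other move adds three boxes, apart from the last two, which add three together. So the number $g_0$ of moves satisfies $0\leq 3g_0-3-kk'\leq 2$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
By Serre duality we may assume $k\leq k'$. Since $\rho_{\sL}\geq 0$, we have $g\geq g_0:=\lceil kk'/3\rceil+1$. The empty partition is realizable in genus $g-g_0$ and even degree. By Corollary \ref{cor:moves} and Lemma \ref{lem:fill}, the rectangle is realizable in genus $g$.

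The last two moves have type (S), so by Proposition \ref{prop:step} we may take all the terms to be stable. The term $\sE_{k-k'}$ has degree $d$ and at least $k$ sections. Its determinant is a generic line bundle twisted by a multiple of $P$, and is therefore generic.
\end{proof}

\section{Further discussion}

We first treat the cases left out of Theorem \ref{thm:main}(ii).

\begin{rem}\label{rem:small}
By Serre duality, assume $d\leq 2g-2$, so that $k\leq k'$. It is classical that $B^1(X,\sL)$ is nonempty exactly when $d\geq 1$, since a general extension of $\sL$ by $\sO_X$ is then stable.

For general $X$ and $\sL$, the locus $B^2(X,\sL)$ is nonempty exactly when $d\geq\max(g,3)$. If two sections generate the bundle generically, then $\sL$ is effective, so $d\geq g$. Otherwise they lie in a line subbundle of degree at least $g/2+1$, and stability gives $d>g$. The case $g=d=2$ has $\rho_{\sL}<0$. Conversely, $d\geq g$ means $k'\leq g$. For $k'\geq 3$, one move (D) and $k'-1$ moves (S) fill the $2\times k'$ rectangle. For $k'=2$, three moves (S) do.
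\end{rem}

\begin{rem}
The generality of the determinant is used in two essential ways. It makes the points $x_a$ distinct, whereas for canonical determinant they coincide in pairs. It also supplies the parameter $v$ in Proposition \ref{prop:exc}. For this reason the argument does not give the modified expected dimension of \cite{os,o-t} for special determinants. Nor does it describe the components, for varying determinant, which lie over proper subvarieties of $\Pic^d(X)$.
\end{rem}

\begin{rem}
The loci in Theorem \ref{thm:main} are determinantal of the expected dimension, hence Cohen-Macaulay. Our argument is a dimension count and gives no control of tangent spaces. We have not proved that the trace-free Petri map is injective at every point of these loci, or that they are irreducible when $\rho_{\sL}>0$.
\end{rem}

\appendix
\section{Examples}\label{app}

We illustrate Lemma \ref{lem:fill}, labeling each box by the move which adds it. On the left, $(g,d,k)=(9,14,4)$ and $\rho_{\sL}=0$. Here $(b,c)=(1,2)$, and moves $1$ and $4$ have type (D). On the right, $(g,d,k)=(10,18,5)$ and $\rho_{\sL}=2$. Here $(b,c)=(2,2)$, and only move $1$ has type (D).
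$$
\begin{array}{cccccc}
1&1&2&3&4&4\\
1&2&4&5&6&7\\
2&3&5&6&7&8\\
3&5&6&7&8&9
\end{array}
\qquad\qquad
\begin{array}{ccccc}
1&1&2&3&4\\
1&2&3&4&5\\
2&3&6&7&8\\
5&6&7&8&9\\
6&7&8&9&10
\end{array}
$$

\end{document}
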